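\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\mi}{\hat\mu}
\newcommand{\bmu}{\bar\mu}
\newcommand{\step}[1]{\vskip .3cm\noindent{\bf #1}\vskip .2cm}

\begin{document}

\title[Closed Reeb orbits and missing indices]{Multiplicity of closed Reeb orbits on the\\ standard contact sphere with one missing index}
\author{Claude}
\date{Autonomous unpublished manuscript}

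\begin{abstract}
We prove that a contact form on the standard contact sphere $S^{2n+1}$, degenerate or not, has at least $n+1$ simple closed Reeb orbits as soon as its closed orbits miss a single index $p>n$. This extends the theorem of \c{C}ineli, Ginzburg and G\"urel on dynamically convex forms, where every index $p\leq n+1$ is required to be missing. The proof rests on a result that needs no hypothesis on the indices: for every contact form with finitely many simple closed orbits, the Morse type numbers satisfy $c_j\leq c_{j+2}$ in all degrees and alternate between two values $m$ and $m+1$ above degree $n$. It also follows that a non-degenerate form with finitely many simple closed orbits is dynamically convex unless it has good closed orbits of every index greater than $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the conjecture that every contact form supporting the standard contact structure on $S^{2n+1}$ has at least $n+1$ simple closed Reeb orbits. We prove it, without any non-degeneracy assumption, for all contact forms whose closed orbits miss \emph{one} index $p>n$. The proof goes through a restriction on the Morse type numbers that holds for \emph{every} contact form on the sphere with finitely many simple closed orbits.

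We first recall what is known. Irrational ellipsoids show that the bound $n+1$ cannot be improved, and the conjecture is a theorem for $n=1$ \cite{CGH,GHHM,LL}. For $n\geq 2$, leaving aside pinching and symmetry conditions, the results fall into two groups.

The first group assumes non-degeneracy and asks less and less of the indices. The bound $n+1$ is due to Long and Zhu \cite{LZ} for convex hypersurfaces and to Gutt and Kang \cite{GK} for dynamically convex forms. In \cite{DLLW,GGM} only a few indices near zero are excluded, together with a condition on the mean indices. Fan and Zhao \cite{FZ} assume instead that all mean indices are at least one. Abreu and Macarini \cite{AM} showed, on the sphere and on many other contact manifolds, that it suffices to exclude orbits with zero mean index and good orbits with index $\pm p$, for one integer $p$ of the parity in which the equivariant symplectic homology vanishes. They also asked what can be said about arbitrary forms with finitely many closed orbits.

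The second group allows degenerate orbits but uses the full strength of dynamical convexity. For a long time the best bound was about $n/2$ \cite{LZ,GG}. The sharp bound was obtained by \c{C}ineli, Ginzburg and G\"urel \cite{CGG1}, who thereby settled Ekeland's conjecture for smooth convex hypersurfaces. In \cite{CGG2} they conjectured that a non-degenerate form with finitely many simple closed orbits is always dynamically convex, and proved that it has no orbit of negative mean index.

Theorem \ref{thm:main} below reaches the conclusion of the second group from a hypothesis of the kind used in the first. The reason that one index can replace dynamical convexity is Theorem \ref{thm:morse}. When there are finitely many simple closed orbits, the excess of the Morse type numbers over the contact Betti numbers is \emph{the same in all degrees greater than $n$}. If it vanishes in one of these degrees, then it vanishes in every degree. In particular, the conjecture of \cite{CGG2} is reduced to the exclusion of a single index; see Theorem \ref{thm:dc}.

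We do not prove the multiplicity conjecture for all contact forms. What remains open is described in Section \ref{sec:questions}.

\section{Main results}

\subsection{Multiplicity of closed orbits}

Throughout, $n\geq1$ and $\alpha$ is a smooth contact form supporting the standard cooriented contact structure on $S^{2n+1}$. Closed orbits may be iterated unless they are called simple. We write $A(\ga)$ for the period of a closed orbit $\ga$ and $\mi(\ga)$ for its mean index. The lower and upper semicontinuous extensions of the Conley--Zehnder index are denoted by $\mu_-(\ga)\leq\mu_+(\ga)$. When $\ga$ is non-degenerate, both equal the index $\mu(\ga)$, and $\ga$ is \emph{good} if $\mu(\ga)$ has the parity of the index of the underlying simple orbit.

\begin{definition}
An integer $p$ is a missing index of $\alpha$ if no closed orbit $\ga$ satisfies $\mu_-(\ga)\leq p\leq\mu_+(\ga)$.
\end{definition}

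Thus $\alpha$ is dynamically convex precisely when every $p\leq n+1$ is a missing index.

\begin{theorem}\label{thm:main}
Let $\alpha$ be a possibly degenerate contact form on the standard contact sphere $S^{2n+1}$. If $\alpha$ has a missing index $p>n$, then it has at least $n+1$ simple closed orbits.
\end{theorem}

\begin{remark}[Comparison with previous results]
The case $p=n+1$ contains the lower bound in \cite[Theorem A]{CGG1}. The hypothesis is strictly weaker than dynamical convexity for $n\geq2$; see Section \ref{sec:examples}. Compared with \cite[Theorem 1]{AM} on the sphere, we drop non-degeneracy, the condition on the mean indices and the condition on $-p$. On the other hand, we need $p>n$, which is not required there.
\end{remark}

An isolated closed orbit $\ga$ has a local equivariant homology $C_*(\ga)$ with rational coefficients. We use its variational definition, recalled in Section \ref{sec:local}. It is finite dimensional and vanishes outside the degrees $[\mu_-(\ga),\mu_+(\ga)]$. We call $\ga$ \emph{visible} if $C_*(\ga)\neq0$. The \emph{Morse type numbers} of $\alpha$ are
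\[
c_j=\sum_\ga\dim C_j(\ga),\qquad j\in\Z,
\]
where the sum runs over all closed orbits. If $\alpha$ is non-degenerate, $c_j$ is the number of good closed orbits of index $j$. For an irrational ellipsoid, $c_j=1$ for $j=n+2,n+4,\dots$ and $c_j=0$ otherwise. These values are the contact Betti numbers of the sphere.

\begin{theorem}\label{thm:morse}
Let $\alpha$ be any contact form on the standard contact sphere $S^{2n+1}$ with finitely many simple closed orbits. Then the numbers $c_j$ are finite and
\[
c_j\leq c_{j+2}\quad\text{for every } j\in\Z.
\]
Moreover, there is an integer $m\geq0$ such that
\[
c_{n+1}=c_{n+3}=c_{n+5}=\dots=m\qquad\text{and}\qquad c_{n+2}=c_{n+4}=c_{n+6}=\dots=m+1.
\]
\end{theorem}

\begin{remark}[Relation to the resonance identities]
The resonance identities \cite{Vi,LLW} determine the asymptotic average of $(-1)^jc_j$. Theorem \ref{thm:morse} determines each $c_j$ with $j>n$, up to the one unknown $m$.
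\end{remark}

In the non-degenerate case we obtain the following alternative.

\begin{theorem}\label{thm:dc}
Let $\alpha$ be a non-degenerate contact form on the standard contact sphere $S^{2n+1}$ with finitely many simple closed orbits. Then either $\alpha$ is dynamically convex, or every integer greater than $n$ is the index of a good closed orbit.
\end{theorem}

A simple orbit $\ga$ of a non-degenerate form is \emph{alternating} if $\ga^2$ is not good. By \cite[Theorem A]{CGG3}, a non-degenerate dynamically convex form on $S^{2n+1}$ with finitely many simple closed orbits has exactly $n+1$ non-alternating ones and at most $\max\{0,n-2\}$ alternating ones. This gives the following partial answer to \cite[Question 3]{AM}.

\begin{corollary}
Let $\alpha$ be a non-degenerate contact form on $S^{2n+1}$ with no good closed orbit of index $p$, for some $p>n$. Then the number of simple closed orbits is either infinite or between $n+1$ and $\max\{n+1,2n-1\}$. On $S^5$ it is three or infinite.
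\end{corollary}

\subsection{Multiplicity of elliptic closed orbits}

The proof of Theorem \ref{thm:main} also gives information on stability. For dynamically convex forms the next result is contained in \cite{CGG1,CGG3}.

\begin{theorem}\label{thm:elliptic}
Suppose that $\alpha$ has finitely many simple closed orbits and a missing index $p>n$. Then it has $n+1$ simple closed orbits whose periods have pairwise irrational ratios. For at least two of them, all eigenvalues of the linearized return map lie on the unit circle and none is a root of unity.
\end{theorem}

\subsection{Applications in examples}\label{sec:examples}

Let $G\subset U(n+1)$ be a finite group acting freely on $S^{2n+1}$. A contact form on the quotient with finitely many simple closed orbits lifts to such a form on the sphere, and orbits with incommensurable periods project to distinct orbits. Theorem \ref{thm:elliptic} therefore implies the following bound, which is sharp for lens spaces.

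\begin{corollary}
Consider a possibly degenerate contact form supporting the standard contact structure on $S^{2n+1}/G$. Suppose that, for some $p>n$, no contractible closed orbit satisfies $\mu_-\leq p\leq\mu_+$. Then there are at least $n+1$ simple closed orbits.
\end{corollary}

\begin{remark}[A missing index without dynamical convexity]
Let $n\geq2$, let $\lambda_0>\dots>\lambda_{n-1}>0$ have irrational ratios, and put $I_j=\pi|z_j|^2$. For small $\ep>0$ consider the star-shaped hypersurface
\[
\lambda_0I_0+\dots+\lambda_{n-1}I_{n-1}+\ep I_n\Big(1-\frac{2I_0}{I_0+\dots+I_n}\Big)=1,
\]
and compare it with the ellipsoid with frequencies $\lambda_0,\dots,\lambda_{n-1},\ep$. The ratio $\mi/A$ is close to $2\sum\lambda_j$ on every closed orbit, so a bound on the index gives a bound on the period. For small $\ep$, the orbits of bounded period are of two kinds. Those on the $z_j$-axes, $1\leq j\leq n-1$, have the same indices as on the ellipsoid. Those in the $(z_0,z_n)$-plane have $[\mu_-,\mu_+]\subset[a-2,a]$, where $a$ is the index of an iterate of the $z_0$-axis orbit of the ellipsoid. Hence $\mu(\ga)-1\geq n+3$ is a missing index, where $\ga$ is the simple orbit on the $z_1$-axis. But the simple orbit on the $z_0$-axis has index $n$.
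\end{remark}

\subsection{Organization of the paper}

Section \ref{sec:prelim} sets up a finite dimensional model of the action functional and proves the properties that we need. Section \ref{sec:IR} contains a version of index recurrence. Theorem \ref{thm:morse} is proved in Section \ref{sec:proofmorse}, and Theorems \ref{thm:main}, \ref{thm:dc} and \ref{thm:elliptic} in Section \ref{sec:proofmain}. Section \ref{sec:questions} lists some questions.

\section{Preliminaries}\label{sec:prelim}

From now on $\alpha$ has finitely many simple closed orbits $\ga_1,\dots,\ga_r$. We set
\[
A_i=A(\ga_i),\qquad \rho_i=\mi(\ga_i)/A_i .
\]
We fix an even number $N>0$ divisible by the order of every root of unity that is an eigenvalue of the linearized return map of some $\ga_i$. A number $t>0$ is \emph{regular} if it is not the period of a closed orbit. If $t$ is regular, then so is $t/k$ for every integer $k\geq1$.

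\subsection{The index of iterated orbits}

Let $\psi(x)=1-2(x-\lfloor x\rfloor)$ for $x\notin\Z$ and $\psi(x)=0$ for $x\in\Z$. This function is odd and $1$-periodic. Let $e^{2\pi\sqrt{-1}\theta_{ij}}$ be the non-real eigenvalues of modulus one and of the first kind of the return map of $\ga_i$, listed with multiplicity. Then $\mi(\ga_i)-2\sum_j\theta_{ij}$ is an integer. Let $e_i\leq n$ be the number of irrational $\theta_{ij}$, and define
\begin{equation}\label{eq:bmu}
\bmu_i(k)=k\mi(\ga_i)+\sum_j\psi(k\theta_{ij}),\qquad k\in\Z .
\end{equation}
We use the following standard facts; see \cite[Chapter 8]{Lo} and \cite[Section 4]{GG}.
\begin{itemize}
\item[(I1)] The function $\bmu_i$ is odd and integer valued. The parity of $\bmu_i(k)$ depends only on $\gcd(k,N)$.
\item[(I2)] For $k\geq1$ we have $\mu_-(\ga_i^k)\leq\bmu_i(k)\leq\mu_+(\ga_i^k)$. The differences $\mu_\pm(\ga_i^k)-\bmu_i(k)$ depend only on $\gcd(k,N)$.
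\item[(I3)] The nullity of $\ga$ is $\mu_+(\ga)-\mu_-(\ga)$, and $\mi(\ga)-n\leq\mu_-(\ga)\leq\mu_+(\ga)\leq\mi(\ga)+n$.
\end{itemize}
For (I1), note that $2x+\psi(x)$ is an even integer if $x\in\Z$ and an odd integer otherwise. In (I2), $\bmu_i(k)$ is the index of the non-degenerate part of the linearized flow along $\ga_i^k$ plus the mean index of its unipotent part. The differences are the indices $\mu_\pm$ of a path of unipotent matrices. They have the stated signs and do not change under iteration of that path.

\subsection{Finite dimensional reduction}

We identify $(S^{2n+1},\alpha)$ with a star-shaped hypersurface $\{H=1\}\subset\C^{n+1}$, where $H$ is positively homogeneous of degree two, and smooth and positive away from the origin. The Reeb flow is the Hamiltonian flow of $H$. The gradient of $H$ is globally Lipschitz, and we fix a Lipschitz constant $\kappa_0\geq2$.

Consider the real Hilbert space $L^2=L^2(\R/\Z;\C^{n+1})$ and the operator $L=-\sqrt{-1}\,d/ds$, whose spectrum is $2\pi\Z$. Given $\Lambda>0$, let $E=E_\Lambda$ be the sum of the eigenspaces with eigenvalues in $[-\Lambda,\Lambda]$. Write $\dim E=2D_\Lambda$, and note that $D_\Lambda\equiv n+1 \pmod 2$. Let $B$ be the closed unit ball of $E$.

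We recall the saddle point reduction of Amann and Zehnder \cite{AZ}; see also \cite[Chapter 4]{Lo}. Let $F\colon L^2\to\R$ be positively homogeneous of degree two, with $\nabla F$ Lipschitz with constant less than $\Lambda$. Put
\[
\mathcal A_F(z)=\tfrac12\langle Lz,z\rangle-F(z).
\]
For $x\in E$, the function $y\mapsto\mathcal A_F(x+y)$ on $E^\perp\cap W^{1,2}$ is strictly convex in the positive modes and strictly concave in the negative ones. By the contraction principle it has a unique critical point $y_F(x)$, which is a saddle point. The function
\[
a_F(x)=\mathcal A_F(x+y_F(x))
\]
is positively homogeneous of degree two and has Lipschitz gradient. The map $x\mapsto x+y_F(x)$ identifies its critical points with the solutions of $Lz=\nabla F(z)$. Set
\[
Y(F)=\{x\in\partial B;\ a_F(x)\leq0\}.
\]
By the saddle point property, $F\leq F'$ implies $a_F\geq a_{F'}$, and hence $Y(F)\subset Y(F')$.

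Call $F$ \emph{regular} if $Lz=\nabla F(z)$ has no non-zero solution. By Euler's identity, zero is then a regular value of $a_F|_{\partial B}$. We will use the following invariance property.
\begin{itemize}
\item[(H)] Along a segment $F_\sigma$ of regular functions the homology of $Y(F_\sigma)$ is constant. If $F_\sigma\leq F'_\sigma$ are two such segments, the rank of $\widetilde\HH_*(Y(F_\sigma))\to\widetilde\HH_*(Y(F'_\sigma))$ is constant.
\end{itemize}
Indeed, $a_{F_\sigma}|_{\partial B}$ varies continuously in the $C^1$-topology. So, for small $\ep>0$ and $\sigma$ close to $\sigma_0$, the inclusion of $Y(F_\sigma)$ in $\{a_{F_{\sigma_0}}\leq\ep\}\cap\partial B$ is an isomorphism in homology. These inclusions commute with those in (H).

For $t>0$ and $\Lambda>\kappa_0t$, let $a_t$ and $Y_t=Y_t^\Lambda$ correspond to $F(z)=t\int_0^1H(z)\,ds$. This $F$ is regular if and only if $t$ is. The sets $Y_t$ increase with $t$ and are invariant under the circle action by rotation of loops. The substitution $z(s)\mapsto z(ks)$ identifies the fixed point set of $\Z_k\subset S^1$:
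\begin{equation}\label{eq:fixed}
(Y_t^\Lambda)^{\Z_k}\cong Y_{t/k}^{\Lambda/k}.
\end{equation}
For regular $t$ and a given coefficient field, define
\[
P_t(X)=\sum_j\dim\HH_{j+D_\Lambda}(B,Y_t)\,X^j,\qquad b(t,\Lambda)=P_t(1).
\]
For small $t$, Wirtinger's inequality shows that the segment from $t\int H(z)$ to $t\int|z|^2$ is regular. Thus $Y_t$ has the homology of the unit sphere in the span of the non-positive modes, that is,
\begin{equation}\label{eq:start}
P_t=X^{n+1}\quad\text{for small }t>0.
\end{equation}

\subsection{Local homology}\label{sec:local}

We have $\partial_ta_t(x)=-\int H(x+y)\,ds<0$ for $x\neq0$, where $y=y_F(x)$. So the equation $a_{\tau(x)}(x)=0$ defines an $S^1$-invariant function $\tau$ on an open subset of $\partial B$, with locally Lipschitz gradient, and $Y_{t'}\setminus Y_t=\{t<\tau\leq t'\}$. The critical set of $\tau$ consists of one circle $S_\ga$ at the level $A(\ga)$ for each closed orbit $\ga$ with $\kappa_0A(\ga)<\Lambda$. If $\ga=\ga_i^k$, its isotropy group is $\Z_k$.

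Near $S_\ga$ the loops $x+y$ avoid the origin, so $\tau$ is smooth there by the implicit function theorem in $W^{1,2}$. Its Hessian is a positive multiple of that of $a_{A(\ga)}$. By \cite[Theorem 6.1.1]{Lo}, the Morse index of the latter is $D_\Lambda$ plus the index $\mu_-$ of the linearized Hamiltonian flow in $\C^{n+1}$, and the nullities agree. This flow is the direct sum of the linearized Reeb flow and the identity of the plane spanned by the radial and Reeb directions. Consequently, on a slice $\Sigma\subset\partial B$ transverse to $S_\ga$, the function $\tau$ has
\begin{equation}\label{eq:index}
\text{index }\ D_\Lambda-1+\mu_-(\ga)\qquad\text{and nullity }\ \mu_+(\ga)-\mu_-(\ga).
\end{equation}

The \emph{local homology} of $\ga$ in degree $j$ is the homology of the pair
\[
\big(\{\tau<A(\ga)\}\cup S_\ga,\ \{\tau<A(\ga)\}\big)
\]
in degree $j+D_\Lambda-1$. It has an ordinary and an $S^1$-equivariant version. If two regular values $t<t'$ are separated by exactly one period, then the homology of $(Y_{t'},Y_t)$, in either version, is the direct sum of the local homologies of the orbits with that period; see \cite{Ch}. We denote by $C_*(\ga)$ the equivariant local homology over $\Q$, and set
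\[
C_\ga(X)=\sum_j\dim C_j(\ga)\,X^j .
\]
The next lemma is the theory of Gromoll and Meyer \cite{GM1,GM2} in our setting; compare \cite{LLW}.

\begin{lemma}\label{lem:local}
Let $\ga=\ga_i^k$.
\begin{itemize}
\item[(a)] The polynomial $C_\ga$ does not depend on $\Lambda$, and its exponents lie in $[\mu_-(\ga),\mu_+(\ga)]$. If $\ga$ is non-degenerate, it equals $X^{\mu(\ga)}$ when $\ga$ is good and zero otherwise. In general,
\[
C_\ga=X^{\bmu_i(k)}h_i(k),
\]
where the Laurent polynomial $h_i(k)$ depends only on $i$ and $\gcd(k,N)$.
\item[(b)] Over any field, the ordinary local homology of $\ga$ has zero Euler characteristic and vanishes outside the degrees $[\mi(\ga)-n,\mi(\ga)+n+1]$. Its dimension is bounded independently of $\ga$, of $\Lambda$ and of the field.
\item[(c)] There is $q_0$, depending only on $\alpha$, with the following property. For every prime $q>q_0$ not dividing $k$, the equivariant and ordinary local homologies over $\F_q$ have Poincar\'e polynomials $C_\ga$ and $(1+X)C_\ga$, respectively.
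\end{itemize}
\end{lemma}

\begin{proof}
A neighborhood of $S_\ga$ has the form $S^1\times_{\Z_k}\Sigma$. By the equivariant splitting lemma,
\[
\tau|_\Sigma=A(\ga)+|v_+|^2-|v_-|^2+\tau^0(v_0),
\]
where $\tau^0$ is an invariant germ on the kernel of the Hessian, with an isolated critical point.

The germ $\tau^0$ can be taken independent of $\Lambda$. Indeed, let $\Lambda'>\Lambda$ and extend the corresponding function $\tau'$ homogeneously of degree zero. Near the critical circle, its restriction to each fiber $x+(E_{\Lambda'}\ominus E_\Lambda)$ has a non-degenerate critical point with value $\tau(x)$. By the equivariant Morse lemma with parameters, $\tau'$ is the sum of $\tau$ and a non-degenerate quadratic form.

Let $d=\gcd(k,N)$. The orbits $\ga_i^k$ and $\ga_i^d$ have the same nullity. By \eqref{eq:fixed}, the subgroup $\Z_{k/d}$ therefore acts trivially on the kernel, and the two orbits have the same germ $\tau^0$ with the same $\Z_d$-action. So only finitely many germs occur. The integral critical groups of each germ are finitely generated, and over any field its critical groups lie in degrees between zero and the nullity.

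By the shifting theorem, the critical group $K_*$ of $\tau|_\Sigma$ is that of $\tau^0$ shifted by the index \eqref{eq:index}. The action of the generator $g$ of $\Z_k$ on $K_*$ is its action on the critical group of $\tau^0$, multiplied by its determinant on the negative space. By \eqref{eq:fixed} and \eqref{eq:index}, this determinant is $(-1)^{\mu_-(\ga_i^k)-\mu_-(\ga_i)}$. By (I1) and (I2) it depends only on $d$. In particular, $g^N$ acts as the identity on $K_*$.

If $k$ is invertible in the field, the equivariant local homology is the invariant part of $K_*$. Together with (I2), this proves (a). Over any field, the Wang sequence computes the ordinary local homology from the cokernel of $1-g$ on $K_*$ and from its kernel shifted up by one. This proves (b). For (c), take $q_0$ larger than $N$ and than the orders of the torsion subgroups of the critical groups of the finitely many germs. Then the invariant part of $K_*$ has the same graded dimension over $\F_q$ as over $\Q$.
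\end{proof}

We define $h_i(k)$ for all $k\in\Z$ through $\gcd(k,N)$. Thus $h_i(-k)=h_i(k)$ and $h_i(0)=h_i(N)$. By \eqref{eq:start} and Lemma \ref{lem:local}(b),
\begin{equation}\label{eq:euler}
P_t(-1)=(-1)^{n+1}\quad\text{for every regular }t.
\end{equation}

\subsection{The Smith inequality and its equality case}

Let $q$ be an odd prime, and write $\HH^*(BS^1;\F_q)=\F_q[u]$. The following is classical Smith theory.

\begin{proposition}\label{prop:smith}
Let $t$ be regular and $\Lambda>\kappa_0t$. Over $\F_q$ we have $b(t/q,\Lambda/q)\leq b(t,\Lambda)$. If equality holds, then $\HH^*_{S^1}(B,Y_t)$ is a free $\F_q[u]$-module with Poincar\'e series $X^{D_\Lambda}P_t(X)/(1-X^2)$.
\end{proposition}

\begin{proof}
By the localization theorem \cite[Section III.3]{tD}, restriction to the fixed point set is an isomorphism in $\Z_q$-equivariant cohomology after inverting $u$. By \eqref{eq:fixed}, $\HH^*_{\Z_q}(B,Y_t)$ therefore has rank $2b(t/q,\Lambda/q)$ over $\F_q[u]$. The Borel construction for $\Z_q$ is a circle bundle over the one for $S^1$, with Euler class $qu=0$. By the Gysin sequence, $\HH^*_{S^1}(B,Y_t)$ has rank $b(t/q,\Lambda/q)$.

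The Serre spectral sequence converging to this module starts from $\F_q[u]\otimes\HH^*(B,Y_t)$, which is free of rank $b(t,\Lambda)$. The first non-zero differential, if there is one, lowers the rank. Both assertions follow.
\end{proof}

\subsection{Uniform vanishing}

The Floer theoretic counterpart of the next statement is the bound on the length of bars in \cite{GS}, used in \cite{CGG1}. We give a direct proof.

\begin{proposition}\label{prop:vanishing}
There are constants $\kappa>\kappa_0$ and $K_0>0$, depending only on $H$, with the following property. If $t,t'$ are regular, $t'\geq t+K_0$ and $\Lambda\geq\kappa(t'+1)$, then the map $\HH_*(B,Y_t)\to\HH_*(B,Y_{t'})$ vanishes over every field.
\end{proposition}

\begin{proof}
Every function on $L^2$ used below has a gradient whose Lipschitz constant is at most a fixed multiple of $t'+1$. So the reduction applies to all of them if $\kappa$ is large. Put
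\[
F(z)=2t\int_0^{1/2}H(z)\,ds,\qquad F'(z)=F(z)+(t'-t)\int_0^1H(z)\,ds .
\]
For a bounded weight $f\geq0$, the solutions of $Lz=f(s)\nabla H(z)$ are reparametrized closed trajectories of total time $\int f$. Hence the segments from $t\int H$ to $F$ and from $t'\int H$ to $F'$ are regular. By (H), it suffices to show that the inclusion $Y(F)\subset Y(F')$ is null-homotopic.

Fix a smooth loop $w$ supported in $(1/2,1)$ with $\langle Lw,w\rangle=1$. The function $F$ is invariant under translations along $w$. Projecting $w$ to $E$ and rescaling, we obtain for large $\Lambda$ a vector $v\in E$ with
\[
\langle Lv,v\rangle=1,\qquad\|v-w\|\leq c/\Lambda,\qquad\|Lv\|\leq c,
\]
where $c$ depends only on $w$. Write $z=z_0+\ell v$, where $\ell=\langle Lv,z\rangle$. Then $F(z)=F(z_0+\ell(v-w))$. Since $\nabla F$ is $\Lambda$-Lipschitz and vanishes at zero, for $\Lambda\geq4c^2$ we get
\[
|F(z)-F(z_0)|\leq c\|z_0\||\ell|+\frac{c^2\ell^2}{2\Lambda}\leq2c^2\|z_0\|^2+\frac{\ell^2}4 .
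\]
Define
\[
G_1(z)=F(z_0)+2c^2\|z_0\|^2+\tfrac14\ell^2,\qquad G_2(z)=G_1(z)+\tfrac12\ell^2 .
\]
Then
\[
F\leq G_1\leq G_2\leq F+4c^2\|z_0\|^2+\ell^2\leq F'.
\]
The last inequality holds if $K_0$ is large, because $\|z_0\|$ and $|\ell|$ are bounded by a fixed multiple of $\|z\|$. So our inclusion factors through $Y(G_1)\subset Y(G_2)$.

Now $\langle Lz,z\rangle=\langle Lz_0,z_0\rangle+\ell^2$, and $\ell$ vanishes on $E^\perp$. Hence, writing $x=x_0+\ell v$, there is a homogeneous function $a'$ such that
\[
a_{G_1}(x)=a'(x_0)+\tfrac14\ell^2,\qquad a_{G_2}(x)=a'(x_0)-\tfrac14\ell^2 .
\]
If $x\in Y(G_1)$, then $x_0\neq0$ and $a'(x_0)\leq0$. The segment from $x$ to $v$ therefore lies in $\{a_{G_2}\leq0\}\setminus\{0\}$. The radial projections of these segments contract $Y(G_1)$ inside $Y(G_2)$.
\end{proof}

We call $(t,\Lambda)$ \emph{admissible} if $t$ is regular and $\Lambda\geq\kappa(t+1)$. If $(t,\Lambda)$ is admissible and $t>K_0+1$, choose a regular $t_-\in(t-K_0-1,t-K_0)$. By Proposition \ref{prop:vanishing}, we have an injection
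\begin{equation}\label{eq:inject}
\HH_*(B,Y_t)\hookrightarrow\HH_{*-1}(Y_t,Y_{t_-}).
\end{equation}
The number of closed orbits with period in an interval of length $K_0+1$ is bounded. Together with \eqref{eq:start} and Lemma \ref{lem:local}(b), this gives a constant $b_{\max}$ such that
\begin{equation}\label{eq:bounded}
b(t,\Lambda)\leq b_{\max}\quad\text{for all admissible pairs and all fields.}
\end{equation}

\section{Index recurrence}\label{sec:IR}

We need an elementary form of the common index jump and index recurrence theorems \cite{LZ,GG}. As in \cite{CGG1}, it controls the periods as well as the indices, and the recurrence times have bounded gaps.

\begin{lemma}\label{lem:IR}
Given $\ep>0$ and an integer $\ell_0\geq1$, every sufficiently long interval in $(0,\infty)$ contains a number $T$ with the following property. There are integers $k_i>\ell_0$ divisible by $N$ and even integers $d_i$ such that, for every $i$,
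\begin{itemize}
\item[(i)] $|k_iA_i-T|<\ep$, $\ |\rho_iT-d_i|<1$ and $|k_i\mi(\ga_i)-d_i|<1$;
\item[(ii)] $\bmu_i(k_i+\ell)=d_i+\bmu_i(\ell)$ for $1\leq|\ell|\leq\ell_0$;
\item[(iii)] $|\bmu_i(k_i)-d_i|\leq e_i$.
\end{itemize}
\end{lemma}

\begin{proof}
The return times of a linear flow on a torus to a neighborhood of the origin have bounded gaps. Hence, given $\eta>0$, every sufficiently long interval contains a large $T$ such that all the numbers
\[
T/(NA_i),\qquad\rho_iT/2,\qquad\theta_{ij}T/A_i
\]
are within $\eta$ of integers. Let $k_i/N$ and $d_i/2$ be the integers closest to the first two. Then $k_iA_i-T$, $\rho_iT-d_i$, $k_i\mi(\ga_i)-d_i$ and the distance from $k_i\theta_{ij}$ to $\Z$ are all $O(\eta)$. This gives (i) for small $\eta$.

If $\theta_{ij}$ is rational, then $k_i\theta_{ij}\in\Z$. If it is irrational, then $\psi$ is continuous at $\ell\theta_{ij}$ for $\ell\neq0$. By \eqref{eq:bmu}, the two sides of (ii) are integers whose difference tends to zero with $\eta$, so they agree for small $\eta$. Likewise, the integer $|\bmu_i(k_i)-d_i|$ is at most $e_i+O(\eta)$, which gives (iii).
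\end{proof}

By (i), the even integer $d_i$ is determined by $\rho_i$ and $T$.

\section{Proof of Theorem \ref{thm:morse}}\label{sec:proofmorse}

\subsection{Outline of the proof}

Over $\F_q$, the number $b(t,\Lambda)$ is bounded and does not decrease when $t$ and $\Lambda$ are multiplied by $q$. It therefore equals its maximum on arbitrarily long intervals. This observation is due to \c{C}ineli, Ginzburg and G\"urel \cite{CGG1}, building on \cite{Se,ShZ,Sh}. They then use dynamical convexity to show that the maximum is one. Smith theory in a finite dimensional model was used for a related Hamiltonian problem in \cite{Al}.

We use instead that on such an interval the Smith inequality is an \emph{equality}, so that the equivariant cohomology is free. The equality case of a rank inequality between a level and its double also appears, for a different purpose, in the work on Riemannian closed geodesics in \cite{CDZ}, which follows a strategy from \cite{OA}. In our setting freeness means that each local generator of degree $j$ removes a homology class of degree $j-1$ and creates one of degree $j+1$.

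A long interval contains a recurrence time $T$, after which the orbits repeat the pattern that they form after time zero. It follows that the differences $c_{j+1}-c_{j-1}$ are, up to a shift of degrees, Betti numbers of the sublevel set just above $T$. In particular they are non-negative, and they vanish for $j>n+1$.

\subsection{Proof of the theorem}

Let $q>q_0$ be a prime. All homology groups have coefficients in $\F_q$. Let $b_q\leq b_{\max}$ be the maximum of $b(t,\Lambda)$ over the admissible pairs.

\step{Step 1. A long interval on which the equivariant cohomology is free}

Choose $\delta>0$ such that every interval of length one in $(0,\infty)$ contains an open interval of length $\delta$ consisting of regular values. This number does not depend on $q$.

Suppose that $b_q$ is attained at $(t_0,\Lambda_0)$. Then $b(t,\Lambda_0)=b_q$ on an open interval $I\subset(t_0/2,t_0)$ of regular values. For every $a\geq0$ and every regular $t\in q^aI$, the pair $(t,q^a\Lambda_0)$ is admissible. By Proposition \ref{prop:smith} and maximality, $b(t,q^a\Lambda_0)=b_q$.

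For large $a$, the interval $q^aI$ contains an open interval $I'\subset(1,\infty)$ of regular values with length $\delta$. Set
\[
J=qI',\qquad\Lambda=q^{a+1}\Lambda_0 .
\]
Then $J\subset(q,\infty)$ has length $\delta q$, and no orbit $\ga_i^k$ with period in $J$ has $k$ divisible by $q$. For regular $t\in J$ we have $b(t,\Lambda)=b(t/q,\Lambda/q)=b_q$. Hence $\HH^*_{S^1}(B,Y_t)$ is free over $\F_q[u]$.

Let $t<t'$ be regular values in $J$ separated by exactly one period. By Lemma \ref{lem:local}(c), the module $\HH^*_{S^1}(Y_{t'},Y_t)$ is finite dimensional, with Poincar\'e polynomial $X^{D_\Lambda-1}\sum C_\ga$. Every homomorphism from it to a free module vanishes. So the sequence of the triple $(B,Y_{t'},Y_t)$ reduces to
\[
0\to\HH^*_{S^1}(B,Y_{t'})\to\HH^*_{S^1}(B,Y_t)\to\HH^*_{S^1}(Y_{t'},Y_t)\to0 .
\]
Taking Poincar\'e series gives $(P_t-P_{t'})/(1-X^2)=X^{-1}\sum C_\ga$. Summing over consecutive periods, we obtain
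\begin{equation}\label{eq:transport}
P_{t'}-P_t=(X-X^{-1})\sum_{t<A(\ga)<t'}C_\ga\qquad\text{for all regular }t<t'\text{ in }J.
\end{equation}

We can also locate the exponents of $P_t$. Let $t\in J$ be regular with $t>\inf J+K_0+1$. By \eqref{eq:inject} and Lemma \ref{lem:local}(b),(c), every exponent $j$ of $P_t$ satisfies
\begin{equation}\label{eq:support}
\mi(\ga)-n\leq j\leq\mi(\ga)+n+1\quad\text{for some visible $\ga$ with }t-K_0-1<A(\ga)<t.
\end{equation}
Let $V$ be the set of those $i$ for which $\ga_i$ has a visible iterate. It is not empty, since $P_t\neq0$ and we may take $q$ large. If the orbit in \eqref{eq:support} is an iterate of $\ga_i$, then $i\in V$ and
\begin{equation}\label{eq:line}
|j-\rho_it|\leq K_1,
\end{equation}
where $K_1$ does not depend on $q$.

\step{Step 2. The ratios $\rho_i$, $i\in V$, are positive}

Let $\rho=\min_{i\in V}\rho_i$, and suppose that $\rho\leq0$. For large $q$, choose regular $t<t'$ in $J$ with $t>\inf J+K_0+1$ and $t'-t\geq\delta q/2$. Let $S$ be the sum in \eqref{eq:transport}. Then, coefficient by coefficient,
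\[
S=X(P_t-P_{t'})(1+X^2+X^4+\cdots)\leq XP_t\,(1+X^2+X^4+\cdots).
\]
Thus every coefficient of $S$ is at most $b_{\max}$. By \eqref{eq:line}, every exponent of $S$ is greater than $\rho t-K_1$.

Take $i\in V$ with $\rho_i=\rho$. Among any $N$ consecutive iterates of $\ga_i$, at least one is visible. Each visible iterate with period in $(t,t')$ contributes to $S$ in a degree at most $\rho t+n$, because $\rho\leq0$. Therefore
\[
\frac{\delta q}{2NA_i}-2\leq b_{\max}(K_1+n+1),
\]
which is false for large $q$. Hence $\rho>0$. By (I3), the numbers $c_j$ are finite and vanish for $j\leq-n$.

\step{Step 3. The homology near a recurrence time}

Fix a large $R>0$ and let $\mathcal S=\bigcup_iA_i\Z$. Choose $\ep\in(0,1)$ smaller than a third of the distance between any two distinct points of $\mathcal S\cap[-R-1,R+1]$. Choose $\ell_0$ with $\ell_0A_i>R$ for all $i$. For every sufficiently large $q$, Lemma \ref{lem:IR} provides $T$, $k_i$ and $d_i$ with
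\[
[T-R-K_0-2,\ T+R]\subset J .
\]

Call $s\in[-R,R]$ \emph{allowed} if its distance from $\mathcal S$ is at least $\ep$. The numbers $\pm\ep$ are allowed, and there is an allowed number between any two points of $\mathcal S\cap[-R,R]$. If $s$ is allowed, then $T+s$ is regular, and $A(\ga_i^{k_i+\ell})<T+s$ if and only if $\ell A_i<s$.

By Lemmas \ref{lem:local}(a) and \ref{lem:IR}(ii), the orbit $\ga_i^{k_i+\ell}$ with $|\ell|\leq\ell_0$ has Poincar\'e polynomial $X^{d_i}C_{i,\ell}$, where
\begin{equation}\label{eq:Cil}
C_{i,\ell}=X^{\bmu_i(\ell)}h_i(\ell)\quad(\ell\neq0),\qquad C_{i,0}=X^{\bmu_i(k_i)-d_i}h_i(0).
\end{equation}
For $\ell>0$, $C_{i,\ell}$ is the polynomial of $\ga_i^\ell$.

Let $K_2=K_1+n+2+R\max_{i\in V}\rho_i$. Since $T>q$, for large $q$ any two of the intervals $[d_i-K_2,d_i+K_2]$, $i\in V$, are equal or disjoint. For $t,t'\in[T-R,T+R]$, these intervals contain all exponents occurring in the terms of \eqref{eq:transport}. Apply to that identity the linear map
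\[
X^{d_i+j}\mapsto X^j,\qquad i\in V,\ |j|\leq K_2,
\]
and denote by $Q_s$ the image of $P_{T+s}$. For allowed $s<s'$ we get
\begin{equation}\label{eq:Q}
Q_{s'}-Q_s=(X-X^{-1})\sum_{s<\ell A_i<s'}C_{i,\ell}.
\end{equation}
The Laurent polynomials $Q_s$ have the following properties.
\begin{itemize}
\item[(Q1)] Their coefficients are non-negative integers, $Q_s(1)=b_q$ and $Q_s(-1)=(-1)^{n+1}$.
\item[(Q2)] For $s>0$, every exponent of $Q_s$ is at least $\rho s-K_1-1$.
\item[(Q3)] Every exponent of $Q_\ep$ is at most $n+1$.
\end{itemize}
Property (Q1) follows from \eqref{eq:euler}, since the $d_i$ are even. Property (Q2) follows from \eqref{eq:line}. For (Q3), apply \eqref{eq:support} with $t=T+\ep$. The orbit there is $\ga_i^k$ with $i\in V$ and $k\leq k_i$. By Step 2 and Lemma \ref{lem:IR}(i), its mean index is less than $d_i+1$. The exponent is therefore at most $d_i+n+1$.

\step{Step 4. The Morse type numbers}

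Take an allowed $s\geq R/2$. By \eqref{eq:Q},
\[
Q_\ep=Q_s+(X^{-1}-X)\sum_{A(\ga)<s}C_\ga .
\]
Let $j<\rho R/2-K_1-n-2$. By (Q2), $X^j$ does not occur in $Q_s$. By (I3), every orbit contributing to $c_{j\pm1}$ has period less than $s$. Hence
\begin{equation}\label{eq:key}
\text{the coefficient of $X^j$ in $Q_\ep$ is }\ c_{j+1}-c_{j-1}.
\end{equation}
The numbers $c_j$ do not depend on our choices, and $R$ is arbitrarily large. So (Q1) and (Q3) imply that $c_{j+1}\geq c_{j-1}$ for all $j$, with equality for $j\geq n+2$. For large $R$ we also get
\[
Q_\ep=\sum_{j\leq n+1}(c_{j+1}-c_{j-1})X^j .
\]
The coefficients with $j\equiv n+1\pmod2$ add up to $c_{n+2}$, and the others add up to $c_{n+1}$. Put $m=c_{n+1}$. Evaluating at $X=-1$ gives $c_{n+2}=m+1$. This proves Theorem \ref{thm:morse}. \qed

\medskip
Evaluating at $X=1$, we also find that
\begin{equation}\label{eq:bq}
b_q=2m+1\quad\text{for every sufficiently large prime }q.
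\end{equation}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:dc} and \ref{thm:elliptic}}\label{sec:proofmain}

The three theorems follow from the next proposition. Its proof compares the two sides of a recurrence time, as in \cite{CGG1,CGG3}. Let $r_0\leq r$ be the number of those $i$ for which $\ga_i^N$ is visible, and set
\[
\nu=n+1-r_0 .
\]

\begin{proposition}\label{prop:m=0}
Suppose that $m=0$. Then the following hold.
\begin{itemize}
\item[(a)] The visible closed orbits have distinct periods. If $y_1,y_2,\dots$ is their list in order of increasing period, then $C_{y_j}=X^{n+2j}$.
\item[(b)] Every non-zero polynomial $h_i(k)$ is equal to $X^\nu$.
\item[(c)] We have $\nu\geq0$. If $\nu=0$, there are at least two values of $i$ for which $\ga_i^N$ is visible and $e_i=n$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) By Theorem \ref{thm:morse}, $c_j=0$ for every $j\equiv n+1\pmod2$. Fix $t_1>0$ and $\Lambda\geq\kappa(t_1+1)$. Take a prime $q$ for which \eqref{eq:bq} holds and which is larger than $q_0$ and than every $t_1/A_i$. By \eqref{eq:bq} and \eqref{eq:euler}, for each regular $t<t_1$ we have $P_t=X^a$ with $a\equiv n+1\pmod2$.

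Suppose that $P_t$ passes from $X^a$ to $X^{a'}$ as $t$ crosses a period. By the exact sequence of the triple, the total ordinary local homology at this level has dimension at most two. By Lemma \ref{lem:local}(c), there are two possibilities. Either no orbit at this level is visible, and $a'=a$. Or exactly one is visible, with $C_\ga=X^j$ and $j\equiv n\pmod 2$. In the second case the exact sequence gives
\[
X^j+X^{j+1}=X^{a+1}+X^{a'}.
\]
By parity, $j=a+1$ and $a'=a+2$. Since $t_1$ is arbitrary, (a) follows by induction from \eqref{eq:start}.

(b) Use Step 3 of Section \ref{sec:proofmorse} with a large $R>N\max_iA_i+1$. By (Q1) and \eqref{eq:bq}, each $Q_s$ is a power of $X$. By (a) and \eqref{eq:key}, $Q_\ep=X^{n+1}$. By (a), each $h_i(k)$ is zero or a power of $X$.

Note that an identity $X^{a'}-X^a=(X-X^{-1})S$, where the Laurent polynomial $S$ has non-negative coefficients, forces
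\[
a'-a=2S(1)\qquad\text{and}\qquad S=X^{a+1}+X^{a+3}+\dots+X^{a'-1}.
\]
Applying this to \eqref{eq:Q} with $s=-\ep$ and $s'=\ep$, we get
\begin{equation}\label{eq:center}
Q_{-\ep}=X^{n+1-2r_0},\qquad\sum_iC_{i,0}=X^n+X^{n-2}+\dots+X^{n+2-2r_0}.
\end{equation}

Now let $s$ decrease from $-\ep$. Since $h_i(-\ell)=h_i(\ell)$, the polynomial $Q_s$ changes exactly when $s$ crosses $-A(y_1),-A(y_2),\dots$, and each time the sum in \eqref{eq:Q} is a single power of $X$. So the exponent of $Q_s$ drops by two at each crossing. Consequently, if $y_j=\ga_i^\ell$ with $\ell\leq N$, then
\[
C_{i,-\ell}=X^{n+2-2r_0-2j},\qquad\text{while}\qquad C_{i,\ell}=X^{n+2j}.
\]
Multiply these two identities. By \eqref{eq:Cil} and the fact that $\bmu_i$ is odd, we obtain $h_i(\ell)^2=X^{2\nu}$. Every value of $h_i$ is attained for some $1\leq\ell\leq N$, so (b) follows.

(c) By (I3) and Lemma \ref{lem:IR}(i), the exponents of $C_{i,0}$ lie in $[-n,n]$. So \eqref{eq:center} gives $r_0\leq n+1$, that is, $\nu\geq0$. Suppose that $\nu=0$. Then the non-zero $C_{i,0}$ are equal to $X^{\bmu_i(k_i)-d_i}$, and both $X^n$ and $X^{-n}$ occur among them. By Lemma \ref{lem:IR}(iii), $e_i=n$ for the two corresponding values of $i$.
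\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:elliptic}]
We may assume that $\alpha$ has finitely many simple closed orbits. Since $p$ is a missing index, $c_p=0$ by Lemma \ref{lem:local}(a). As $p>n$, Theorem \ref{thm:morse} gives $p\equiv n+1\pmod2$ and $m=0$.

By Proposition \ref{prop:m=0}(a), there is a closed orbit $\ga=\ga_i^k$ with $C_\ga=X^{p+1}$. The interval $[\mu_-(\ga),\mu_+(\ga)]$ contains $p+1$ but not $p$, so $\mu_-(\ga)=p+1$. By Proposition \ref{prop:m=0}(b) and (I2),
\[
\nu=p+1-\bmu_i(k)=\mu_-(\ga)-\bmu_i(k)\leq0 .
\]
Hence $r\geq r_0\geq n+1$, which is Theorem \ref{thm:main}.

By Proposition \ref{prop:m=0}(c), in fact $\nu=0$ and $r_0=n+1$. If $\ga_i^N$ is visible, so are all the iterates $\ga_i^{kN}$. Visible orbits have distinct periods, so the periods of these $n+1$ simple orbits have pairwise irrational ratios. Two of them have $e_i=n$, which is the last assertion of Theorem \ref{thm:elliptic}.
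\end{proof}

\begin{remark}[Invisible orbits]
In this proof, the condition $p\notin[\mu_-(\ga),\mu_+(\ga)]$ was used only for visible orbits.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:dc}]
Suppose that some $p>n$ is not the index of a good closed orbit. Then $c_p=0$, so $m=0$ by Theorem \ref{thm:morse}. Simple orbits are good, and Proposition \ref{prop:m=0}(a) gives $\mu(\ga_i)\geq n+2$ for every $i$. We have $\mu(\ga_i^k)=\bmu_i(k)$ and $\psi(x+y)\geq\psi(x)+\psi(y)-1$. Therefore \eqref{eq:bmu} yields
\[
\mu(\ga_i^{k+1})\geq\mu(\ga_i^k)+\mu(\ga_i)-n\geq\mu(\ga_i^k)+2 .
\]
So every closed orbit has index at least $n+2$.
\end{proof}

\section{Final questions}\label{sec:questions}

The proofs leave two integers between our results and the full multiplicity conjecture. The first is the number $m$ of Theorem \ref{thm:morse}.

\vskip .2cm
\noindent{\bf Question 1:} Is $m=0$ for every contact form on the standard sphere with finitely many simple closed orbits?
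\vskip .2cm

For non-degenerate forms, a positive answer is equivalent to the dynamical convexity conjecture of \cite{CGG2}. It would give the bound $n+1$ for such forms with no hypothesis on the indices. For degenerate forms with $m=0$, Proposition \ref{prop:m=0} gives $n+1-\nu$ simple closed orbits. Here $\nu\geq0$ is the common shift of the local homology of all visible orbits.

\vskip .2cm
\noindent{\bf Question 2:} If $m=0$, is $\nu=0$?
\vskip .2cm

Positive answers to both questions would prove the multiplicity conjecture on the sphere.

Finally, apart from local Morse theory, the proof of Theorem \ref{thm:morse} rests on Propositions \ref{prop:smith} and \ref{prop:vanishing}. One expects analogues of both for fillings with vanishing symplectic homology, which cover many of the examples in \cite{AM}. We have not proved such analogues.

\vskip .2cm
\noindent{\bf Question 3:} Consider a contact manifold of dimension $2n+1$ with a filling whose first Chern class and symplectic homology vanish. Does every contact form on it with finitely many simple closed orbits satisfy $c_j\leq c_{j+2}$, with equality for $j>n$?

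\end{document}
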